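\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\GG}{{\mathbb G}}
\newcommand{\CalC}{\mathcal{C}}
\newcommand{\CalR}{\mathcal{R}}
\newcommand{\CalU}{\mathcal{U}}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Absolutely continuous spectrum for quasicrystals]
{Absolutely continuous spectrum for cut and project quasicrystals in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study operators of finite range over cut and project colourings of $\ZZ^d$, $d\geq 2$. For a dense set of totally irrational slopes and almost every phase, we prove that all elliptic operators of finite range have purely absolutely continuous spectrum. This includes the non-separable Sturmian Hamiltonians on $\ZZ^d$ at every coupling. We also construct a strictly ergodic system on which the absolutely continuous spectrum is not constant. Thus the one-dimensional theorems of Kotani and of Last and Simon fail in every dimension $d\geq 2$.
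\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

The subject of this paper is the spectral type of quasicrystals in more than one dimension.

A quasicrystal is usually described by a strictly ergodic, aperiodic Delone dynamical system of finite local complexity, and its electrons by an operator of finite range. Lenz and Stollmann \cite{LS} proved that the integrated density of states of such an operator is a uniform limit of counting functions. With Klassert \cite{KLS} they showed that its jumps come from compactly supported eigenfunctions. They also pointed out that nothing was known about spectral types beyond dimension one. The survey \cite{DEG} still lists the matter among its open problems.

In dimension one, two theorems govern the absolutely continuous spectrum. By Kotani's theorem \cite{Kot}, an aperiodic ergodic potential with finitely many values almost surely has none (see \cite{Rem} for Jacobi matrices). By the theorem of Last and Simon \cite{LaS}, it is the same for all members of a minimal family. For Sturmian potentials, the basic cut and project models, the spectrum is purely singular continuous for every irrational slope, every phase and every nonzero coupling \cite{DKL}.

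In higher dimensions most rigorous work concerns separable potentials, where the problem reduces to convolutions of measures on the line. Damanik, Gorodetski and Solomyak \cite{DGS} proved that the density of states of the square Fibonacci Hamiltonian is absolutely continuous for almost all pairs of small couplings; see \cite{DG,Lec,ARW} for further results on this model and on such convolutions. For non-separable quasicrystals one knows examples of compactly supported eigenfunctions \cite{KLS,DEFM}, and singular continuous spectrum is generic in a space of all Delone sets \cite{LS2}. Absolutely continuous spectrum has been obtained at high energy for certain smooth almost periodic potentials \cite{KL,KS}, and it has been announced for the weakly disordered Anderson model in dimension $d\geq 3$ \cite{OAI}. These results are perturbative, and their potentials do not have finite local complexity.

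We will show that a cut and project quasicrystal of dimension $d\geq 2$ can have the spectral type of a crystal. For a dense set of totally irrational slopes, all elliptic operators of finite range have purely absolutely continuous spectrum, almost surely (Theorem \ref{main}). There is no condition on the energy or on the size of the potential. To our knowledge this is the first proof of absolutely continuous spectrum for non-separable, strictly ergodic, aperiodic potentials with finitely many values. We also show that in a general strictly ergodic system the words ``almost surely'' cannot be omitted: locally indistinguishable configurations may have purely absolutely continuous and purely singular continuous spectrum, respectively (Theorem \ref{hull}).

The slopes in Theorem \ref{main} are extremely well approximated by rational ones. We obtain nothing for almost every slope or for algebraic slopes. In particular, the spectral type of the Penrose tiling remains open.

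The proof rests on a stability theorem for layered media (Theorem \ref{layer}). A small change in one entry of a rational slope cuts a periodic structure into thick periodic slabs, separated by walls. The walls reflect strongly however far apart they are, and in dimension one this destroys the absolutely continuous spectrum. In higher dimensions there is a quasimomentum parallel to the walls. We show that a change of energy acts on the phases of the reflected waves in a way that can be imitated by a change of this quasimomentum. Integration over the quasimomentum then removes the interference, and the spectral measures converge in total variation.

Several ingredients have a history. Constructions by rapid periodic approximation go back to Anosov and Katok \cite{AK} and, for Schr\"odinger operators, to Avron and Simon \cite{AS}. The use of a linear flow on a torus to study a secular equation is due to Barra and Gaspard \cite{BG} in the context of quantum graphs. Letting a complex quasimomentum tend to infinity is an idea of Thomas \cite{Tho}. The category argument for Theorem \ref{hull} follows Simon \cite{Sim}.

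\medskip

Section \ref{Setting} contains the definitions and the results. Section \ref{Waves} studies waves in a periodic medium and proves the relation between energy and quasimomentum just described. Theorem \ref{layer} is proved in Section \ref{Layering}, Theorem \ref{main} in Section \ref{Cut}, and Theorem \ref{hull} in Section \ref{Dependence}.

\section{Setting and results}\label{Setting}

We fix an integer $d\geq 2$. The standard basis of $\ZZ^d$ is $e_1,\ldots,e_d$, and $|x|=\sum_j|x_j|$. For a selfadjoint operator $H$ on $\ell^2(\ZZ^d)$ we write $H(x,y)$ for its entries and $\mu(H)$ for the spectral measure of $\delta_0$. The norm of a measure is its total variation.

\begin{definition}
A selfadjoint operator $H$ on $\ell^2(\ZZ^d)$ is \emph{elliptic of range $r\geq1$ with bound $\Lambda$} if $H(x,y)=0$ for $|x-y|>r$ and
$$|H(x,y)|\leq\Lambda,\qquad |H(x,x+re_j)|\geq\Lambda^{-1}\qquad(x,y\in\ZZ^d,\ 1\leq j\leq d).$$
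It is \emph{$q$-periodic} if it commutes with the translations by $q\ZZ^d$.
\end{definition}

Every Schr\"odinger operator $\Delta+V$ with bounded $V$ is elliptic of range one. So is every bounded nearest neighbour operator whose hopping terms, real or complex, stay away from zero.

Let $\CalC$ be a finite set of colours. A subshift $\Omega\subset\CalC^{\ZZ^d}$ describes a coloured Delone dynamical system of finite local complexity. As in \cite{LS}, a family $(H_\omega)_{\omega\in\Omega}$ of selfadjoint operators is an \emph{operator of finite range} if $H_\omega(x,x+y)$ vanishes for large $|y|$ and depends only on $y$ and on the restriction of $\omega(x+\cdot)$ to a fixed finite set. We call the family \emph{elliptic} if all $H_\omega$ are elliptic with the same range.

Next we describe the cut and project systems. Let $m\geq1$ and $\TT^m=\RR^m/\ZZ^m$.

\begin{definition}
A function $c:\TT^m\to\CalC$ is \emph{admissible} if it is not almost everywhere constant, its points of discontinuity form a null set, and its restriction to each circle parallel to a coordinate axis has finitely many discontinuities.
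\end{definition}

The level sets of $c$ are the windows. Polytopes and, more generally, semialgebraic windows satisfy the last two conditions. A \emph{slope} $A\in\RR^{m\times d}$ and a \emph{phase} $\theta\in\TT^m$ define the colouring
$$\omega_{A,\theta}(x)=c(\theta+Ax),\qquad x\in\ZZ^d.$$
The phase is \emph{regular} for $A$ if $c$ is continuous at all points $\theta+Ax$. Almost every phase is regular. Let $\Omega_A$ be the closure of the set of colourings with regular phase.

The slope is \emph{totally irrational} if its entries and $1$ are linearly independent over the rationals. In that case $\Omega_A$ is strictly ergodic, and its invariant measure is the image of Lebesgue measure. Indeed, a pattern occurring in $\Omega_A$ corresponds to a set of phases with nonempty interior and null boundary, so it has a uniform positive frequency (compare \cite{Sch}). Moreover, $\Omega_A$ is aperiodic, because the rotation by $Ax$ is ergodic for every $x\neq0$ and $c$ is not almost everywhere constant.

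Here is the main result.

\begin{theorem}\label{main}
Let $d\geq2$ and let $c$ be admissible. Every nonempty open subset of $\RR^{m\times d}$ contains uncountably many totally irrational slopes $A$ with the following property. There is a set of phases $\theta$ of full measure such that, for every elliptic operator $(H_\omega)$ of finite range over $\Omega_A$, the spectrum of $H_{\omega_{A,\theta}}$ is purely absolutely continuous. In particular, the integrated density of states of every such operator is absolutely continuous.
\end{theorem}

The simplest examples are the Sturmian Hamiltonians on $\ZZ^d$.

\begin{coro}\label{sturm}
Let $d\geq2$. There is a dense set of totally irrational $\alpha\in(0,1)^d$ such that, for almost every $\theta$ and all $\lambda\in\RR$, the operator
$$(H\psi)(x)=\sum_{|y-x|=1}\psi(y)+\lambda\,\chi_{[1-\alpha_1,1)}(\theta+\alpha\cdot x\bmod 1)\,\psi(x)$$
has purely absolutely continuous spectrum.
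\end{coro}

\begin{remark}
(a) For $\lambda\neq0$ these potentials are not separable. A sum $\sum_jv_j(x_j)$ with only two values depends on a single variable.

(b) Ellipticity cannot be dropped in Theorem \ref{main}. If there is hopping only along $e_1$, the operator splits into one-dimensional ones, to which Kotani's theorem applies. However, any operator of range $r$ becomes elliptic after adding a small multiple of the sum of the translations by $\pm(r+1)e_j$. So the elliptic operators are norm dense among all operators of finite range.
\end{remark}

Theorem \ref{main} will be derived from the following statement about periodic operators.

\begin{theorem}\label{layer}
Let $d\geq2$. Fix $q,r,R,\Lambda$ and numbers $\tau_0<0<\tau_1<\cdots<\tau_J=\tau_0+1$. For $L$ in an infinite subset of $q\NN$, let $H_L$ and $K_{1,L},\ldots,K_{J,L}$ be elliptic of range $r$ with bound $\Lambda$. Assume that
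\begin{itemize}
\item[(L1)] the $K_{j,L}$ are $q$-periodic, and $H_L$ commutes with the translations by $Le_1$ and by $qe_2,\ldots,qe_d$;
\item[(L2)] $H_L(x,y)=K_{j,L}(x,y)$ whenever $x_1,y_1\in[L\tau_{j-1}+R,\,L\tau_j-R]$.
\end{itemize}
Then $\|\mu(H_L)-\mu(K_{1,L})\|\to0$ as $L\to\infty$.
\end{theorem}

\begin{remark}
Weak convergence is obvious here and holds for $d=1$ as well. The point is convergence in norm. It allows the walls to be totally reflecting, and the slabs to trap waves.
\end{remark}

Our last result concerns the dependence on $\omega$.

\begin{theorem}\label{hull}
Let $d\geq2$ and $\lambda\neq0$. There are a strictly ergodic aperiodic subshift $\Omega$ over $\ZZ^d$ and a Schr\"odinger operator $H_\omega=\Delta+V_\omega$ of finite range, with potential in $\{0,\lambda,\ldots,d\lambda\}$, such that
\begin{itemize}
\item[(i)] $H_\omega$ has purely absolutely continuous spectrum for almost every $\omega$;
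\item[(ii)] $H_\omega$ has purely singular continuous spectrum for $\omega$ in a dense $G_\delta$ subset of $\Omega$.
\end{itemize}
\end{theorem}

\section{Waves in a periodic medium}\label{Waves}

In this section we introduce transfer matrices in the direction $e_1$ and describe their eigenvalues on the unit circle. The main result is Proposition \ref{resonance}.

\medskip

Let $H$ be elliptic of range $r$ and commute with the translations by $qe_2,\ldots,qe_d$. For $k\in\CC$ and $k'\in\RR^{d-2}$, define an operator on functions on $\ZZ\times(\ZZ/q\ZZ)^{d-1}$ by
$$(H(k)\psi)(x)=\sum_{y\in\ZZ^d}H(x,x+y)\,e^{i(ky_2+k'\cdot y')}\,\psi(x+y),\qquad y'=(y_3,\ldots,y_d).$$
The parameter $k'$ plays no active role and is suppressed. For real $k$ the operator $H(k)$ is selfadjoint. Comparing moments shows that $\mu(H)$ is the average, over $(k,k')\in[0,2\pi]^{d-1}$, of the spectral measures of $\delta_0$ for $H(k)$.

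Put $M=rq^{d-1}$, and let $\Phi_n\in\CC^{2M}$ be the restriction of $\psi$ to the layers $n-r\leq x_1<n+r$. By ellipticity, the equation $H(k)\psi=E\psi$ in the layer $x_1=n$ can be solved for the values in the layer $n+r$, and also for those in the layer $n-r$. So it maps $\Phi_n$ to $\Phi_{n+1}$ by an invertible matrix which is entire in $(k,E)$. For real $k$ define the \emph{flux}
$$Q_n(\Phi_n)=\im\sum_{x_1\geq n>y_1}\overline{\psi(x)}\,H(k)(x,y)\,\psi(y).$$
The $M\times M$ matrix in this sum is block triangular with invertible diagonal blocks. Hence $Q_n$ is a nondegenerate Hermitian form of signature $(M,M)$. Multiplying the equation by $\overline\psi$ and summing over one layer gives
\begin{equation}\label{flux}
Q_n(\Phi_n)-Q_{n+1}(\Phi_{n+1})=\im E\sum_{x_1=n}|\psi(x)|^2.
\end{equation}

Now let $K$ be elliptic and $q$-periodic. Let $T(k,E)$ be the matrix taking $\Phi_0$ to $\Phi_q$, and put $Q=Q_0=Q_q$. If $k$ is real and $T\Phi=z\Phi$ with $\Phi\neq0$, then \eqref{flux} yields
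\begin{equation}\label{eigenflux}
(1-|z|^2)\,Q(\Phi)=\im E\sum_{0\leq x_1<q}|\psi(x)|^2,
\end{equation}
and the last sum is positive.

\begin{lemma}\label{basic}
Let $k$ be real.

{\rm(a)} If $\im E>0$, then $T(k,E)$ has no eigenvalue of modulus one. The form $Q$ is positive definite on the sum $X^+$ of the generalized eigenspaces with $|z|<1$, and negative definite on the sum $X^-$ of the others. Both spaces have dimension $M$.

{\rm(b)} The operator $K(k)$ has purely absolutely continuous spectrum. Consequently $\mu(K)$ is absolutely continuous.
\end{lemma}

\begin{proof}
(a) The first claim follows from \eqref{eigenflux}. A vector in $X^\pm$ gives a solution that decays as $x_1\to\pm\infty$. Summing \eqref{flux} over the corresponding half line gives the sign of $Q$. The dimensions follow from the signature.

(b) By Floquet theory, $K(k)$ is a direct integral over one real parameter of Hermitian matrices, whose eigenvalues can be chosen analytic. None of them is constant, because $T(k,E)$ has only finitely many eigenvalues for each $E$.
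\end{proof}

We call $p=(k,E)\in\RR^2$ \emph{ordinary} for $K$ if the number of distinct eigenvalues of $T(p)$ equals its maximum over $\CC^2$. This is the nonvanishing of an entire function, so the ordinary points form an open set of full measure. Near an ordinary point the eigenvalues and their Riesz projections are holomorphic.

\begin{lemma}\label{channel}
Let $p$ be ordinary and let $z$ be an eigenvalue with $|z(p)|=1$. Near $p$, the matrix $T$ acts on the generalized eigenspace of $z$ as a scalar $e^{i\varphi}$, where $\varphi$ is holomorphic and real at real points. At real points $Q$ is definite on this space, and $\partial_E\varphi$ is nonzero with the sign of $Q$.
\end{lemma}

\begin{proof}
By Lemma \ref{basic}, $z(k,E+i\varepsilon)$ stays on one side of the unit circle for small $\varepsilon>0$. Hence $Q$ is semidefinite on the generalized eigenspace $Y$ of $z(p)$. At real points $T$ preserves $Q$. Since $z(p)\overline{z'}\neq1$ for every other eigenvalue $z'$, the space $Y$ is $Q$-orthogonal to all other generalized eigenspaces. So $Q$ is nondegenerate on $Y$, and therefore definite.

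Definiteness persists at nearby real points. There $T$ is unitary on the generalized eigenspace, so it is a scalar of modulus one. By analytic continuation it is a scalar at nearby complex points too. Finally, dividing \eqref{eigenflux} by $\im E$ and letting $\im E\to0$ gives $2\,\partial_E\varphi\,Q(\Phi)>0$.
\end{proof}

We call such an eigenspace a \emph{channel}, $\varphi$ its \emph{phase function}, and the sign of $Q$ its \emph{sign}. The following proposition says that a combination of phase functions cannot depend on the energy alone.

\begin{prop}\label{resonance}
Let $\varphi_1,\ldots,\varphi_n$ be phase functions of elliptic $q$-periodic operators, not necessarily the same, defined on a common connected open set. Let $c_1,\ldots,c_n\in\RR$. If $\sum_ic_i\,\partial_k\varphi_i$ vanishes identically, then so does $\sum_ic_i\,\partial_E\varphi_i$.
\end{prop}

\begin{proof}
Let $K$ be one of the operators and $\varphi$ one of its phase functions. Put $w=e^{ik}$ and $\zeta=e^{i\varphi/q}$. A solution in the channel is $\zeta^{x_1}$ times a $q$-periodic function. Hence $\zeta$ is a root of
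\begin{equation}\label{symbol}
\det\Big(\sum_{|j|+|l|\leq r}\zeta^jw^lC_{j,l}-E\Big)=0,
\end{equation}
where the $C_{j,l}$ are matrices acting on functions on $(\ZZ/q\ZZ)^d$. By ellipticity $C_{\pm r,0}$ and $C_{0,\pm r}$ are invertible. In particular the roots $\zeta$ are finite and nonzero for all $w\neq0$.

Let $w\to\infty$ with $E$ bounded. For a root with $|\zeta|\geq1$ put $\xi=\zeta/w$. The matrix in \eqref{symbol}, divided by $w^r$, equals
$$\sum_{j=0}^r\xi^jC_{j,r-j}+O\Big(\frac{1+|\xi|^r}{|w|}\Big).$$
The first and last coefficients of this matrix polynomial are invertible. So $\xi$ approaches a finite subset of $\CC\setminus\{0\}$ which does not depend on $E$. For a root with $|\zeta|\leq1$ the same holds with $\xi=1/(\zeta w)$. Therefore, if a root is holomorphic in $E$ on a fixed disc, the oscillation of $\log\zeta$ on that disc tends to zero as $w\to\infty$. By Cauchy's estimate,
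\begin{equation}\label{flat}
\partial_E\log\zeta\longrightarrow0\quad\text{as }w\to\infty.
\end{equation}

The roots of all the equations \eqref{symbol} are algebraic functions of $(w,E)$. They are unbranched outside the zero set of some polynomial $P(w,E)\not\equiv0$, which we take divisible by $w$. In the given domain choose $(w_0,E_0)$ such that neither $P$ nor its leading coefficient in $w$ vanishes there. Join $w_0$ to infinity by a path avoiding the zeros of $P(\cdot,E_0)$. For all $E$ in a small disc around $E_0$, the path also avoids the zeros of $P(\cdot,E)$. So the roots $\zeta_i=e^{i\varphi_i/q}$ continue along the path, holomorphically in $E$ on this disc.

By hypothesis $\sum_ic_i\,\partial_w\log\zeta_i=0$. Hence $\sum_ic_i\,\partial_E\log\zeta_i$ does not depend on $w$, and by \eqref{flat} it is zero. The identity theorem finishes the proof.
\end{proof}

\section{The layering theorem}\label{Layering}

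We now prove Theorem \ref{layer}. The Green function of $H_L$ will be written as a rational function of the phase factors which the channels pick up in the slabs. After magnification by $L$, changes of $k$ and $E$ move these factors along two linear flows on a torus. Proposition \ref{resonance} shows that averaging over the first flow includes averaging over the second.

\medskip

It is enough to prove the theorem along a subsequence of any given subsequence. So we may assume that $K_{j,L}\to K_j$ entrywise. We will show that
\begin{equation}\label{goal}
\|\mu(H_L)-\mu(K_1)\|\longrightarrow0.
\end{equation}
This suffices, because \eqref{goal} also applies with $K_{1,L}$ in place of $H_L$.

We cut the slab containing the origin in two and renumber. One period of $H_L$ is then divided by points
$$q=\alpha_1<\beta_1<\alpha_2<\cdots<\alpha_J<\beta_J=L,\qquad\alpha_{J+1}=L+q,$$
of $q\ZZ$ into \emph{slabs} $\alpha_j\leq x_1<\beta_j$ and \emph{walls} $\beta_j\leq x_1<\alpha_{j+1}$. In the $j$-th slab, $H_L$ has the rows of $K_{j,L}$. The walls have bounded length, and $n_j=(\beta_j-\alpha_j)/q$ satisfies $n_j/L\to\ell_j>0$. The last wall is a translate of $0\leq x_1<q$, and there $H_L$ has the rows of $K_{1,L}=K_{J,L}$. Passing to a subsequence, we assume that each wall has constant length and that its entries converge.

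For real $\kappa$, consider $H_L(k)$ on the finite dimensional space of functions with $\psi(x+Le_1)=e^{i\kappa}\psi(x)$. Let $F_L(k,E)$ be the diagonal entry of its resolvent at the origin. The average of $F_L$ over $(\kappa,k,k')\in[0,2\pi]^d$ is the Borel transform of $\mu(H_L)$. For real $k$ and $E$ put
$$g_L(k,E)=\liminf_{\varepsilon\downarrow0}\frac1\pi\int_0^1\im F_L(k+t/L,E+i\varepsilon)\,dt\geq0.$$
Let $G(k,E)=\langle\delta_0,(K_1(k)-E)^{-1}\delta_0\rangle$ and $\rho(k,E)=\pi^{-1}\im G(k,E+i0)$.

\begin{prop}\label{key}
For all $\kappa$ and $k'$, and almost every $(k,E)\in\RR^2$,
$$\liminf_{S\to\infty}\ \liminf_{L\to\infty}\ \frac1S\int_0^Sg_L(k+t/L,E)\,dt\ \geq\ \rho(k,E).$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{layer}, given Proposition \ref{key}]
By Lemma \ref{basic}, $\mu(H_L)$ and $\mu(K_1)$ have densities $\rho_L$ and $\rho_\infty$, and $\rho_\infty$ is the average of $\rho$ over $(k,k')$. By Fatou's lemma and periodicity in $k$, for almost every $E$ the number $\rho_L(E)$ is at least the average of $g_L(k,E)$ over $(\kappa,k,k')$. This average does not change if $g_L(k,E)$ is replaced by $S^{-1}\int_0^Sg_L(k+t/L,E)\,dt$. We apply Fatou's lemma in $L$ and then in $S$, and obtain
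$$\liminf_{L\to\infty}\rho_L(E)\geq\rho_\infty(E)\quad\text{for almost every }E.$$
Both densities have integral one. Hence $\|\rho_L-\rho_\infty\|_1=2\int(\rho_\infty-\rho_L)_+$, which tends to zero by dominated convergence.
\end{proof}

It remains to prove Proposition \ref{key}. We fix $\kappa$ and $k'$ and work in a small complex neighbourhood of a point $p_0$ which is ordinary for all $K_j$. Countably many such neighbourhoods cover almost all of $\RR^2$.

At $p_0$, the transfer matrix of $K_j$ splits $\CC^{2M}$ into a contracting subspace, an expanding subspace and the channels. For large $L$ and $(k,E)$ near $p_0$, the transfer matrix $T_{j,L}$ of $K_{j,L}$ has corresponding Riesz subspaces, and we keep the same names for them. Applying the Riesz projections to fixed vectors, we obtain bases of these subspaces which are holomorphic in $(k,E)$ and converge as $L\to\infty$. Let $X_j^+$ be the sum of the contracting subspace and the positive channels, and let $X_j^-$ be the sum of the remaining subspaces. For the limit $K_j$, real $k$ and $\im E>0$, these are the spaces of Lemma \ref{basic}, because of the sign of $\partial_E\varphi$. Put
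$$Z_j^+=T_{j,L}^{\,n_j}\big|_{X_j^+},\qquad Z_j^-=T_{j,L}^{-n_j}\big|_{X_j^-}.$$
We collect these matrices, written in our bases, into one block diagonal matrix $Z_L(k,E)$.

\begin{lemma}\label{rational}
There are polynomials $N_L(k,E,Z)$ and $D_L(k,E,Z)$ in the entries of a block diagonal matrix $Z$, with holomorphic coefficients, which converge locally uniformly to limits $N$ and $D$. For real $k$ and $\im E>0$ they satisfy
\begin{itemize}
\item[(a)] $D_L\neq0$ and $N_L/D_L=F_L$ at $Z=Z_L(k,E)$;
\item[(b)] $D\neq0$ and $N/D=G$ at $Z=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The solutions in the $j$-th slab are parametrized by $y_j^\pm\in X_j^\pm$ through
$$\Phi_{\alpha_j}=y_j^++Z_j^-y_j^-,\qquad\Phi_{\beta_j}=Z_j^+y_j^++y_j^-.$$
Let $W_j$ be the transfer matrix across the $j$-th wall. The equation $(H_L(k)-E)\psi=\delta_0$ becomes
$$\Phi_{\alpha_{j+1}}=W_j\Phi_{\beta_j}\quad(j<J),\qquad\Phi_{\alpha_1}=W_Je^{-i\kappa}\Phi_{\beta_J}+\sigma,$$
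where the vector $\sigma$ accounts for the source $\delta_0$. The number $F_L=\psi(0)$ is a component of $e^{-i\kappa}\Phi_{\beta_J}$. We regard this as a square linear system for the $y_j^\pm$, with $Z$ as a free parameter. Let $D_L$ be its determinant, and define $N_L$ by Cramer's rule. Convergence is clear, and (a) holds because a selfadjoint matrix has no nonreal eigenvalue.

For $Z=0$ the limiting system decouples into one equation for each wall. By \eqref{flux}, $W_j$ does not increase the flux. So it maps nonzero vectors of $X_j^-$ to vectors of negative flux, and these do not lie in $X_{j+1}^+$ (indices modulo $J$). Thus $D\neq0$. The equation at the last wall describes the solution of $(K_1(k)-E)\psi=\delta_0$ which decays in both directions. This gives (b).
\end{proof}

Number the channels of all slabs by $i=1,\ldots,n$. If the $i$-th channel has sign $\epsilon_i$ and belongs to the $j$-th slab, put
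$$a_i=\epsilon_i\,\ell_j\,\partial_E\varphi_i>0,\qquad b_i=\epsilon_i\,\ell_j\,\partial_k\varphi_i.$$
For a real point $p$, let $\GG$ be the closure of the line $\RR b(p)$ in $\RR^n/2\pi\ZZ^n$.

\begin{lemma}\label{generic}
For almost every real $p$ near $p_0$ we have $D(p,0)\neq0$ and $\RR a(p)\subset\GG$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{rational}(b) and analyticity. By Kronecker's theorem, the second says that $\nu\cdot b(p)=0$ implies $\nu\cdot a(p)=0$ for all $\nu\in\ZZ^n$. Fix $\nu$. Either $\nu\cdot b$ vanishes only on a null set, or it vanishes identically. In the latter case $\nu\cdot a$ vanishes identically by Proposition \ref{resonance}.
\end{proof}

From now on $p=(k,E)$ is a fixed point with these two properties. For $\xi\in\CC^n$, let $Z\cdot\xi$ be the matrix obtained from $Z$ by multiplying the block of the $l$-th channel by $e^{i\xi_l}$, for $l=1,\ldots,n$.

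\begin{lemma}\label{zoom}
The matrices $Z_L(p)$ are bounded, and their blocks outside the channels tend to zero. Locally uniformly in $(t,s)\in\CC^2$,
$$Z_L(k+t/L,E+s/L)=Z_L(p)\cdot(tb+sa)+o(1).$$
\end{lemma}

\begin{proof}
Outside the channels we take high powers of matrices whose spectral radius is uniformly less than one. Consider the $l$-th channel, lying in the $j$-th slab, and let $B_L$ be the matrix of $T_{j,L}^{\epsilon_l}$ on it. By Lemma \ref{channel}, $B_L$ converges to the scalar $e^{i\epsilon_l\varphi_l}$ uniformly near $p$, together with its derivatives. Hence
$$B_L(k+t/L,E+s/L)=B_L(p)\exp\Big(\frac{i(tb_l+sa_l)}{\ell_jL}\Big)+o(1/L).$$
The matrices $B_L(p)$ preserve Hermitian forms which converge to a definite form. So all their powers are uniformly bounded. Raising the last equation to the power $n_j\sim\ell_jL$ proves the claim.
\end{proof}

Let $\CalU$ be the set of all $U\cdot\xi$, where $U$ is a limit point of the sequence $Z_L(p)$ and $\xi\in\GG$. It is compact and $\GG$-invariant. For $U\in\CalU$ we define entire functions
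$$D_U(t,s)=D\big(p,U\cdot(tb+sa)\big),\qquad N_U(t,s)=N\big(p,U\cdot(tb+sa)\big),$$
and we put $F_U=N_U/D_U$.

\begin{lemma}\label{limit}
Let $U\in\CalU$.
\begin{itemize}
\item[(a)] As $\im s\to\infty$, we have $D_U(t,s)\to D(p,0)$ and $\im F_U(t,s)\to\pi\rho(p)$, uniformly in $U$ and in real $t$.
\item[(b)] For real $t$ and $\im s>0$ we have $D_U(t,s)\neq0$ and $\im F_U(t,s)\geq0$.
\item[(c)] There is no real $s$ for which $D_U(\cdot,s)$ vanishes identically.
\end{itemize}
\end{lemma}

\begin{proof}
Since all $a_i$ are positive, $U\cdot(tb+sa)\to0$ as $\im s\to\infty$. So (a) follows from Lemma \ref{rational}(b).

If $U$ is a limit point of $Z_L(p)$, then (b) follows from Lemma \ref{rational}(a), Lemma \ref{zoom} and Hurwitz's theorem. Here we use that $D_U(t,\cdot)\not\equiv0$, by (a). Then (b) also holds for $U\cdot tb$ with $t$ real. Another application of Hurwitz's theorem extends it to all of $\CalU$.

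If $D_U(\cdot,s)\equiv0$, then $D(p,U\cdot(\xi+sa))=0$ for all $\xi\in\GG$. Since $\RR a\subset\GG$, the function $D_U(0,\cdot)$ vanishes on $\RR$. This contradicts (a).
\end{proof}

The functions $F_U$ have poles at real points, so we must take boundary values with some care. Consider any pair $(\mathcal N,\mathcal D)$ of functions holomorphic near $\{|t|\leq2,\ |s|\leq1\}$ such that $\mathcal D\neq0$ for $t\in[0,1]$ and $\im s>0$. Put
$$f(s)=\int_0^1\frac{\mathcal N(t,s)}{\mathcal D(t,s)}\,dt,\qquad\im s>0.$$
We call the pair \emph{good} if there are $\delta\in(0,1)$ and a path $\gamma$, obtained from $[0,1]$ by replacing finitely many disjoint subintervals by semicircles, such that
\begin{itemize}
\item $\mathcal D$ has no zero on $\gamma\times\{|s|\leq\delta\}$;
\item $\mathcal D(\cdot,i\delta/2)$ has no zero on the closed half discs between $\gamma$ and $[0,1]$.
\end{itemize}
For a good pair, $f(s)$ equals the integral over $\gamma$ for $s$ near $i\delta/2$, by Cauchy's theorem. The equality extends to the upper half of the disc $|s|<\delta$, so $f$ continues holomorphically to $s=0$. Both conditions are stable under small uniform perturbations. Thus goodness is an open property, and $f(0)$ depends continuously on a good pair.

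Let $f_U$ be the function associated with $(N_U,D_U)$. We set
$$h(U)=\pi^{-1}\im f_U(0)\quad\text{if this pair is good},\qquad h(U)=0\quad\text{otherwise}.$$
Then $h$ is nonnegative and lower semicontinuous on $\CalU$.

\begin{lemma}\label{mean}
For every $U\in\CalU$ we have $\int_\GG h(U\cdot\xi)\,d\xi=\rho(p)$, where $d\xi$ is normalized Haar measure.
\end{lemma}

\begin{proof}
We first show that the pair of $U\cdot s_0a$ is good for all real $s_0$ outside a discrete set. Let $\Gamma\subset\CC^2$ be the zero set of $D_U$, an analytic curve. By Lemma \ref{limit}(c), it contains no line $s=s_0$ with $s_0$ real. So the real points at which $\Gamma$ is not locally a graph $t=t(s)$ form a discrete set. We exclude the values $s_0$ for which such a point lies in $[0,1]\times\{s_0\}$, and also the zeros of $D_U(0,\cdot)$ and $D_U(1,\cdot)$.

For any other $s_0$, the function $D_U(\cdot,s_0)$ has finitely many zeros in $[0,1]$, all interior. Near each of them $\Gamma$ is a graph $t=t(s)$. By Lemma \ref{limit}(b), $t(s)$ is not real for $\im s>0$. So it stays in one open half plane when $s$ is near $s_0$ and $\im s>0$. We bypass the zero along a small semicircle in the other half plane. For small $\delta$ this path has the required properties.

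The function $f_U$ has nonnegative imaginary part in the upper half plane. We have just seen that its Herglotz measure has the density $s\mapsto h(U\cdot sa)$ outside a discrete set. This measure has no atom. Indeed, for real $s_0$ and $0<\varepsilon\leq1$,
$$0\leq\varepsilon\,\im F_U(t,s_0+i\varepsilon)\leq\im F_U(t,s_0+i).$$
By Lemma \ref{limit}(c), the middle term tends to zero with $\varepsilon$ for all but finitely many $t\in[0,1]$. So $\varepsilon\,\im f_U(s_0+i\varepsilon)\to0$ by dominated convergence. By Lemma \ref{limit}(a), the Herglotz representation has no linear term. Thus
$$\im f_U(iy)=\int_\RR\frac{y}{s^2+y^2}\,h(U\cdot sa)\,ds,\qquad y>0.$$
Replace $U$ by $U\cdot\xi$ and integrate over $\xi\in\GG$. Since $\RR a\subset\GG$, the right side becomes $\pi\int_\GG h(U\cdot\xi)\,d\xi$. As $y\to\infty$, the left side tends to $\pi\rho(p)$ by Lemma \ref{limit}(a).
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
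Write $h$ as the increasing limit of nonnegative continuous functions $h_l$ on $\CalU$. By Lemma \ref{mean} and Dini's theorem, the averages of $h_l$ over the orbits of $\GG$ increase to $\rho(p)$ uniformly on $\CalU$. The line $\RR b$ is equidistributed in $\GG$. So for each $l$ the means $S^{-1}\int_0^Sh_l(U\cdot tb)\,dt$ converge to these averages, uniformly in $U$. It follows that
\begin{equation}\label{ergodic}
\liminf_{S\to\infty}\ \inf_{U\in\CalU}\ \frac1S\int_0^Sh(U\cdot tb)\,dt\geq\rho(p).
\end{equation}

Now fix $S$. Choose a subsequence which realizes the lower limit in $L$ in the proposition and along which $Z_L(p)$ converges to some $U\in\CalU$. Let $t_0$ be real. Evaluate $N_L$ and $D_L$ at the point $(k+(t_0+t)/L,\,E+s/L)$ and at the corresponding value of $Z_L$. By Lemma \ref{zoom}, the resulting pair of functions of $(t,s)$ converges locally uniformly to the pair of $U\cdot t_0b$. If the latter is good, then $g_L(k+t_0/L,E)\to h(U\cdot t_0b)$. Otherwise $g_L\geq0=h(U\cdot t_0b)$. Fatou's lemma gives
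$$\liminf_{L\to\infty}\frac1S\int_0^Sg_L(k+t/L,E)\,dt\geq\frac1S\int_0^Sh(U\cdot tb)\,dt.$$
Together with \eqref{ergodic} this proves the proposition.
\end{proof}

\section{Absolute continuity for cut and project systems}\label{Cut}

In this section we prove Theorem \ref{main} by changing one entry of the slope at a time.

\medskip

We need operators that are defined for all colourings. A \emph{rule of size $n$} consists of a range $r\leq n$ and of numbers $H(x,x+y)$, given for $|y|\leq r$ with $y$ zero or lexicographically positive, which depend only on $y$ and on the colours in $x+[-n,n]^d$. The diagonal entries are real, and the remaining entries are determined by selfadjointness. Let $\CalR_n$ be the set of those rules of size $n$ whose operators are elliptic of range $r$ with bound $n$. Then $\CalR_n\subset\CalR_{n+1}$. Every elliptic operator of finite range over a subshift comes from a rule in some $\CalR_n$, since we may assign the value $1$ to patterns that do not occur.

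For a given rule, let $\mu_{A,\theta}$ be the spectral measure of $\delta_0$ for the operator belonging to $\omega_{A,\theta}$. For rational slopes $A,A'$ put
$$d_n(A,A';\theta)=\sup_{\CalR_n}\|\mu_{A,\theta}-\mu_{A',\theta}\|\leq2.$$
This depends only on two periodic colourings, so it is a measurable function of $\theta$.

\begin{lemma}\label{step}
Let $A$ have entries in $q^{-1}\ZZ$, and let $A^{(L)}$ be obtained by adding $1/L$ to one fixed entry. Then, for every $n$,
$$\int_{\TT^m}d_n(A,A^{(L)};\theta)\,d\theta\longrightarrow0\qquad\text{as }L\to\infty\text{ in }q\NN.$$
\end{lemma}

\begin{proof}
We may assume that the entry lies in the first column. Then
$$\omega_{A^{(L)},\theta}(x)=c\big(\theta+Ax+(x_1/L)\eta\big),$$
where $\eta$ is a coordinate vector of $\RR^m$. This colouring has the periods $Le_1,qe_2,\ldots,qe_d$.

Let $\theta$ be regular for $A$. There are only finitely many functions $\tau\mapsto c(\theta+Ax+\tau\eta)$, $x\in\ZZ^d$. Each has period one, has finitely many discontinuities per period, and is continuous at $0$. Choose $\tau_0<0<\tau_1<\cdots<\tau_J=\tau_0+1$ such that all of them are constant on every interval $(\tau_{j-1},\tau_j)$. For $L\tau_{j-1}<x_1<L\tau_j$, the colouring $\omega_{A^{(L)},\theta}$ then agrees with a $q$-periodic colouring. For $j=1$ that colouring is $\omega_{A,\theta}$.

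Now take any sequence of rules in $\CalR_n$, indexed by $L$, with a common range. The resulting operators satisfy the hypotheses of Theorem \ref{layer} with $R=n+1$. As there are only finitely many ranges, we conclude that $d_n(A,A^{(L)};\theta)\to0$. The lemma follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the equations $\sum_{i,j}\nu_{ij}A_{ij}=\nu_0$ with integer coefficients, not all $\nu_{ij}$ being zero. Start from a rational slope $A_1$ in the given open set. Given $A_n$, choose an entry whose coefficient in the $n$-th equation is not zero, and add $1/L_n$ to it to obtain $A_{n+1}$. By Lemma \ref{step} we can take $L_n$ so large that $A_{n+1}$ violates the $n$-th equation and
\begin{equation}\label{summable}
\int_{\TT^m}d_n(A_n,A_{n+1};\theta)\,d\theta\leq2^{-n}.
\end{equation}
If the $L_n$ grow fast enough, the $A_n$ converge to a slope $A$ in the given open set which violates all the equations. So $A$ is totally irrational. Allowing two values of $L_n$ at each step, and making the later steps small, produces uncountably many such slopes.

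By \eqref{summable}, almost every $\theta$ is regular for $A$ and satisfies $\sum_nd_n(A_n,A_{n+1};\theta)<\infty$. Fix such a $\theta$ and a rule in some $\CalR_l$. Then $(\mu_{A_n,\theta})_n$ is a Cauchy sequence in total variation. Its terms are absolutely continuous by Lemma \ref{basic}, and hence so is its limit. By regularity $\omega_{A_n,\theta}\to\omega_{A,\theta}$ pointwise, so the operators converge strongly. The limit is therefore $\mu_{A,\theta}$.

The spectral measure of $\delta_x$ at the phase $\theta$ is $\mu_{A,\theta+Ax}$. Intersecting countably many translates of our set of phases, we obtain a set of full measure on which all these measures are absolutely continuous, for all rules. Finally, the integrated density of states is the distribution function of $\int\mu_{A,\theta}\,d\theta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sturm}]
Let $m=1$ and $c(\theta)=\lfloor n\theta\rfloor$ for $\theta\in[0,1)$, where $n\geq3$. Suppose that $1/n<\alpha_1<1-1/n$. Then $\theta+\alpha\cdot x\bmod1$ lies in $[1-\alpha_1,1)$ if and only if $\omega_{\alpha,\theta}(x+e_1)<\omega_{\alpha,\theta}(x)$. So for each $\lambda$ the operator is elliptic of finite range over $\Omega_\alpha$. Apply Theorem \ref{main} for every $n$.
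\end{proof}

\section{Dependence on the element of the hull}\label{Dependence}

It remains to prove Theorem \ref{hull}. The typical element of our system is rapidly approximated by periodic ones, as before. The walls between the periodic slabs are now chosen to trap waves.

\medskip

We will use the following theorem of Damanik, Sims and Stolz \cite{DSS}. Let $u,v$ be finite words of real numbers with $uv\neq vu$, and form a potential on $\ZZ$ by concatenating independent fair choices between them. Then the Schr\"odinger operator almost surely has pure point spectrum.

For $\omega=(\omega_1,\ldots,\omega_d)$ with $\omega_j\in\{0,\lambda\}^\ZZ$, put $V_\omega(x)=\sum_j\omega_j(x_j)$ and $H_\omega=\Delta+V_\omega$. We regard $\omega$ as the colouring $x\mapsto(\omega_1(x_1),\ldots,\omega_d(x_d))$. The spectral measure $\mu_{\omega,x}$ of $\delta_x$ is a convolution of $d$ one-dimensional spectral measures, and it depends weakly continuously on $\omega$. Let $O_n$ be the set of those $\omega$ for which some open set $I\subset\RR$ of Lebesgue measure less than $1/n$ satisfies
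$$\mu_{\omega,x}(I)>1-1/n\qquad\text{for all }|x|\leq n.$$
The sets $O_n$ are open and decreasing. If $H_\omega$ has pure point spectrum, then $\omega$ lies in all of them. If $\omega$ lies in all of them, then $H_\omega$ has no absolutely continuous spectrum.

\begin{proof}[Proof of Theorem \ref{hull}]
For $j=1,\ldots,d$ we define words by $u_{j,1}=0$, $v_{j,1}=\lambda$ and
$$u_{j,n+1}=u_{j,n}^{\,L_{j,n}}\,w_{j,n},\qquad v_{j,n+1}=u_{j,n}^{\,L_{j,n}+1}\,w_{j,n}.$$
Here $w_{j,n}$ is a concatenation of the blocks $u_{j,n},v_{j,n}$ which contains all four pairs of blocks. The two new words commute only if $w_{j,n}$ commutes with $u_{j,n}$. This does not happen, because two noncommuting words generate a free monoid. At stage $n$ we first choose all the $w_{j,n}$, and then $L_{1,n},\ldots,L_{d,n}$ in this order.

\smallskip

\emph{Choice of the $w_{j,n}$.} By the theorem quoted above, there is for each $j$ a two-sided concatenation $\xi_j$ of $u_{j,n},v_{j,n}$ which contains all four pairs and gives pure point spectrum. Then every translate of $\xi=(\xi_1,\ldots,\xi_d)$ lies in $O_n$.

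Let $l_n$ be the largest integer with $2l_n+1\leq\min_j|u_{j,n}|$. Consider the finitely many $d$-tuples of words of length $2l_n+1$ whose $j$-th member occurs in a pair of blocks $u_{j,n},v_{j,n}$. For each tuple choose a translate of $\xi$ showing it on $[-l_n,l_n]$. As $O_n$ is open, agreement with this translate on some larger interval forces membership in $O_n$. Let $w_{j,n}$ be a piece of $\xi_j$, made of whole blocks, which contains all four pairs and covers all these intervals.

\smallskip

\emph{Choice of $L_{j,n}$.} Consider the periodic sequences generated by $u_{i,n+1}$ for $i<j$ and by $u_{i,n}$ for $i\geq j$, with arbitrary shifts. There are finitely many such tuples, and their one-dimensional spectral measures are absolutely continuous. Convolution with an absolutely continuous measure turns weak convergence of probability measures into convergence in norm. Since $d\geq2$, there is therefore an $R\geq n$ with the following property: changing the $j$-th sequence outside $[-R,R]$ changes $\mu_{\omega,0}$ by at most $2^{-n}$ in norm.

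We take $L_{j,n}$ so large that $|w_{j,n}|\leq2^{-n}|u_{j,n+1}|$, and that uniformly random shifts of the periodic sequences generated by $u_{j,n}$ and $u_{j,n+1}$ can be coupled to agree on $[-R,R]$ with probability at least $1-2^{-n}$.

\smallskip

\emph{The subshift.} Let $\Omega_j$ consist of the sequences all of whose subwords occur in some $u_{j,n}$, and put $\Omega=\Omega_1\times\cdots\times\Omega_d$. Both words of level $n+1$ contain $u_{j,n}$, so $\Omega_j$ is minimal. The frequency of a fixed word in either of them differs from its frequency in the periodic sequence generated by $u_{j,n}$ by $O(2^{-n})$. So $\Omega_j$ is uniquely ergodic, and its invariant measure is the weak limit of the periodic ones. Hence the coordinatewise action of $\ZZ^d$ on $\Omega$ is strictly ergodic.

\smallskip

\emph{Proof of (i).} Join the couplings into a Markov chain, independently for each $j$. By the Borel--Cantelli lemma, almost surely only finitely many of them fail. Then the periodic tuples converge pointwise to a limit $\omega$, whose law is the invariant measure of $\Omega$. Their spectral measures at the origin are absolutely continuous and form a Cauchy sequence in norm. So $\mu_{\omega,0}$ is almost surely absolutely continuous. By invariance the same holds for all $\mu_{\omega,x}$.

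\smallskip

\emph{Proof of (ii).} Every word of $\Omega_j$ of length $2l_n+1$ occurs in a pair of blocks of level $n$. By the choice of the $w_{j,n}$, the set $O_n\cap\Omega$ meets every nonempty cylinder of $\Omega$ based on $[-l_n,l_n]$. Since $l_n\to\infty$ and the $O_n$ decrease, each $O_n\cap\Omega$ is dense. So $H_\omega$ has no absolutely continuous spectrum on a dense $G_\delta$ set. The set of $\omega$ for which $H_\omega$ has no eigenvalues is a $G_\delta$ by \cite{Sim}, and it is dense by (i) and minimality. The intersection of the two sets gives (ii).

Finally, no $\Omega_j$ is periodic, since otherwise all $\mu_{\omega,x}$ would be absolutely continuous. Thus $\Omega$ is aperiodic.
\end{proof}

\end{document}
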